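\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\head}[1]{\par\vspace{4ex}\noindent{\large\bf #1}\par\vspace{2ex}\noindent}
\newcommand{\item}[1]{\par\vspace{2ex}\noindent{\bf #1}}

\begin{document}

\begin{center}
{\Large\bf Hypergeometric Fuchsian equations

\vspace{1ex}
and the positivity of instanton numbers}

\vspace{5mm}
Claude. Autonomous unpublished manuscript
\end{center}

\noindent
{\bf Abstract.}
The genus zero Gromov--Witten invariants of the quintic threefold, and of
twelve other Calabi--Yau threefolds, are determined by a Fuchsian equation of
order four with three singular points. We study its solutions in the plane cut
from the conifold point to infinity. The ratio of the first two solutions has
no critical points there, and its modulus and argument are monotone along
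the cut.

We deduce that for all thirteen threefolds the genus zero Gromov--Witten
invariants and the instanton numbers are positive in every degree. We also
prove the law of growth predicted for the quintic by Candelas, de la Ossa,
Green and Parkes in 1991, with an explicit constant.

\vspace{3mm}
\noindent
2020 MSC numbers: 14N35, 14J33, 34M03, 33C20

\head{1. Introduction}
For a number of Calabi--Yau threefolds, the counting of rational curves
reduces to the study of a hypergeometric equation
\begin{equation}\label{eq}
\theta^4y=x(\theta+a)(\theta+1-a)(\theta+b)(\theta+1-b)\,y,
\qquad \theta=x\,\dd/\dd x .
\end{equation}
It is Fuchsian, with singular points $0,1,\infty$. Our only standing
assumption is

\vspace{1ex}
\noindent
(H) {\it The parameters are real and $0<a\leq b\leq\frac12$.}

\vspace{1ex}
\noindent
Put
$$\Lambda(s)=\frac{\Gamma(a+s)\Gamma(1-a+s)\Gamma(b+s)\Gamma(1-b+s)}
{\Gamma(a)\Gamma(1-a)\Gamma(b)\Gamma(1-b)\,\Gamma(1+s)^4},\qquad
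\sum_{n\geq0}\Lambda(n+\varepsilon)x^{n+\varepsilon}
=\sum_{k\geq0}J_k(x)\varepsilon^k .$$
The functions $J_0,\dots,J_3$ form a Frobenius basis of solutions of
\eqref{eq}. Let $t=J_1/J_0$ and $q=e^t$. Then $q$ is a local coordinate at
$x=0$, and $J_2/J_0-t^2/2$ is holomorphic at this point.

\vspace{2ex}\noindent
{\bf Definition 1.} {\it Let $\kappa=16\sin^2\pi a\,\sin^2\pi b$. The numbers
$N_d$ and the instanton numbers $n_d$, $d\geq1$, are defined by}
\begin{equation}\label{def}
\kappa\Big(\frac{J_2}{J_0}-\frac{t^2}2\Big)={\rm const}+\sum_{d\geq1}dN_dq^d,
\qquad N_d=\sum_{k\mid d}\frac{n_{d/k}}{k^3}.
\end{equation}

The mirror theorem says that for each threefold in Table 1, with the
parameters listed there, $N_d$ is the genus zero Gromov--Witten invariant of
degree $d$. See [7], [11] for cases 1)--5) and [3], [15] for the weighted
cases. For the quintic, $n_1=2875$, $n_2=609250$, $n_3=317206375$.
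These are virtual counts, and their definition does not fix their sign. For
the local projective plane, for instance, the corresponding sequence begins
with $3,-6,27$.

\begin{center}
\begin{tabular}{|c|l|c|c||c|l|c|c|}\hline
No.& threefold & $a,\ b$ & $\kappa$ & No.& threefold & $a,\ b$ & $\kappa$\\ \hline
1&$X_5\subset\PP^4$&$1/5,\,2/5$&5& 8&$X_{10}\subset\PP(1^3,2,5)$&$1/10,\,3/10$&1\\
2&$X_{4,2}\subset\PP^5$&$1/4,\,1/2$&8& 9&$X_{4,4}\subset\PP(1^4,2^2)$&$1/4,\,1/4$&4\\
3&$X_{3,3}\subset\PP^5$&$1/3,\,1/3$&9& 10&$X_{6,6}\subset\PP(1^2,2^2,3^2)$&$1/6,\,1/6$&1\\
4&$X_{3,2,2}\subset\PP^6$&$1/3,\,1/2$&12& 11&$X_{4,3}\subset\PP(1^5,2)$&$1/4,\,1/3$&6\\
5&$X_{2,2,2,2}\subset\PP^7$&$1/2,\,1/2$&16& 12&$X_{6,2}\subset\PP(1^5,3)$&$1/6,\,1/2$&4\\
6&$X_6\subset\PP(1^4,2)$&$1/6,\,1/3$&3& 13&$X_{6,4}\subset\PP(1^3,2^2,3)$&$1/6,\,1/4$&2\\
7&$X_8\subset\PP(1^4,4)$&$1/8,\,3/8$&2& &&&\\ \hline
\end{tabular}

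\vspace{2mm}
{\small Table 1. Calabi--Yau complete intersections governed by \eqref{eq}.}
\end{center}

The functions $J_0$ and $\theta t$ continue to the cut plane
${\cal D}=\C\setminus[1,\infty)$. Values on the cut $(1,\infty)$ are always
taken from the upper half-plane. We write
$$\alpha=\pi a,\qquad c=\pi\cot\alpha,\qquad \rho_0=-t(1),\qquad
\rho_\infty=\pi/\sin\alpha .$$
Section 2 is devoted to the following result.

\vspace{2ex}\noindent
{\bf Theorem 1.} {\it Assume {\rm (H)}. Then $J_0$ and $\theta t$ are
holomorphic and have no zeros in ${\cal D}$. On the cut one has
$t=-\rho e^{-i\varphi}$, where, as $x$ runs from $1$ to $\infty$, the angle
$\varphi$ increases strictly from $0$ to $\alpha$ and the modulus $\rho$
decreases strictly from $\rho_0$ to $\rho_\infty$.}

\vspace{2ex}
In section 3 we express $N_d$ as an integral along the curve
$\rho=\rho(\varphi)$. Together with Theorem 1, this gives our main results.

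\vspace{2ex}\noindent
{\bf Theorem 2.} {\it Assume {\rm (H)}. Then $N_d>0$ for all $d\geq1$. If
$a\geq\frac1{12}$, then also $n_d>0$ for all $d\geq1$. In particular, the
genus zero Gromov--Witten invariants and the instanton numbers of the quintic,
and of every other threefold in Table 1, are positive in every degree.}

\vspace{2ex}\noindent
{\bf Theorem 3.} {\it Assume {\rm (H)}. Then, as $d\to\infty$,}
$$n_d\sim N_d\sim\frac{16\pi^4}{\rho_0^2}\,\frac{e^{\rho_0d}}{d^3\log^2d}.$$

For the quintic $\rho_0\approx7.59$. The growth of the coefficients of the
mirror map, and of the genus one invariants of the quintic, is determined at
the end of the paper.

The law in Theorem 3 was derived heuristically for the quintic in [2], and
extended to higher genus in [1]. Positivity can be observed in the tables
computed since [2]. On the rigorous side, Zinger [17] proved an exponential
upper bound. Krattenthaler and Rivoal [10] proved that $q$ has positive Taylor
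coefficients in $x$, studied its analytic continuation, and made conjectures
on the radius of convergence and the signs of the inverse series. For a class
of parameters including the quintic, Filip [5] proved that the Wronskian of
$J_0$ and $J_1$ has no zeros even on the universal cover, as conjectured in
[4]. To our knowledge, neither Theorem 2 nor Theorem 3 has been proved before,
even for the quintic.

The method comes from Petrov [13], in the form given to it by Gavrilov and
Iliev [6] for Fuchsian systems of order two. Along the cut, the imaginary part
of a ratio of solutions is a Wronskian divided by a square. It therefore keeps
its sign, and this sign controls the ratio in the whole cut plane. The method
applies to \eqref{eq} because, along the cut, $J_0/J_1$ satisfies a real
equation of order two (Proposition 3).

\head{2. The solutions in the cut plane}
We start by writing the $J_k$ as Cauchy integrals with a positive density.

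\vspace{2ex}\noindent
{\bf Proposition 1.} {\it There is a function $V$, analytic on $[1,\infty)$
and positive on $(1,\infty)$, such that
\begin{equation}\label{mellin}
\Lambda(s)=\int_1^\infty V(y)\,y^{-s-1}\dd y\quad(s>-a),\qquad
V(1)=0,\quad V'(1)=\frac{\sqrt\kappa}{4\pi^2}.
\end{equation}
The function $\ell=\theta V/V$ decreases strictly on $(1,\infty)$ from
$+\infty$ to $-a$.}

\vspace{2ex}\noindent
{\bf Proof.} Let $f_a(x)={}_2F_1(a,1-a;1;1-x)$ for $x\geq1$. This function is
positive by Euler's integral, and by [8, 7.512.10]
$$\int_1^\infty f_a(y)\,y^{-s-1}\dd y
=\frac{\Gamma(a+s)\Gamma(1-a+s)}{\Gamma(1+s)^2},\qquad s>-a .$$
Since $\Gamma(a)\Gamma(1-a)=\pi/\sin\pi a$, the function
$$V(x)=\frac{\sin\pi a\,\sin\pi b}{\pi^2}\int_1^xf_a(y)f_b(x/y)\,\frac{\dd y}y$$
satisfies \eqref{mellin}.

The hypergeometric equation gives for $g=\theta f_a/f_a$ the Riccati equation
$$(1-1/x)(\theta g+g^2)+g+a(1-a)=0 .$$
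Thus $g(1)=-a(1-a)$. Applying $\theta$ we get
$$(\theta g+g^2)/x+(1-1/x)(\theta^2g+2g\,\theta g)+\theta g=0 .$$
At $x=1$ this gives $\theta g=-g^2/2<0$. At a first zero of $\theta g$ it would
give $\theta^2g<0$, which is impossible. So $g$ decreases, that is, $f_a$ is a
log-concave function of $\log x$ (extended by zero to $x<1$). The same holds
for $f_b$, and hence for $V$, because convolution preserves log-concavity [9].

Therefore $\ell$ is nonincreasing. It is analytic and tends to $+\infty$ at
$x=1$, so it decreases strictly. Its limit at infinity is the abscissa of
convergence of the integral in \eqref{mellin}. This abscissa is $-a$, since
$\Lambda(s)\to\infty$ as $s\downarrow-a$. $\Box$

\vspace{2ex}
Extend $V$ by zero to $y<1$. Summing a geometric series, we obtain from
\eqref{mellin}
\begin{equation}\label{cauchy}
J_k(x)=\frac1{k!}\int_1^\infty\frac{V(y)\log^k(x/y)}{y-x}\,\dd y .
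\end{equation}
In particular, $J_0$ is holomorphic in ${\cal D}$, is positive on
$(-\infty,1)$, and has positive imaginary part in the upper half-plane. So it
has no zeros in ${\cal D}$. Expanding $(\log x-\log y)^k$ we see that
$t-\log x$ and
$$\Phi=J_2/J_0-t^2/2$$
are holomorphic in ${\cal D}$. So are $\theta t$ and $q$, and $q$ vanishes
only at $x=0$.

For $k\geq1$ the integrand in \eqref{cauchy} is regular at $y=x$. Hence $J_1$
and $J_2$ are real and analytic on the whole half-line $x>0$, and $J_1<0$
there. On the other hand, $\im J_0=\pi V>0$ on the cut. We put
$$M=-J_1,\qquad R=J_2/J_1,\qquad P=J_0/M=-1/t .$$
On the cut $P=\rho^{-1}e^{i\varphi}$, where $\varphi=\arg J_0\in(0,\pi)$.

We shall use the local behaviour at the two ends of the cut. By
\eqref{cauchy},
\begin{equation}\label{one}
J_0(x)+V(x)\log(1-x)\ \hbox{ is holomorphic near }x=1 .
\end{equation}
We put $\beta=V'(1)/J_0(1)>0$. The point $\infty$ is a regular singular point
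with real exponents. Therefore every nonzero rational expression $f$ in the
$J_k$ and their $\theta$-derivatives satisfies
\begin{equation}\label{infty}
f=Cx^{-\nu}(\log x)^j(1+o(1)),\qquad \theta f/f\to-\nu\qquad(|x|\to\infty)
\end{equation}
uniformly in $0\leq\arg x\leq\pi$, for some $C\neq0$, real $\nu$ and integer
$j$. For a solution of \eqref{eq} one has $\nu\geq a$. If $f$ has a finite
limit along the cut, it follows that $f$ tends to this limit uniformly and
$\theta f\to0$.

\vspace{2ex}\noindent
{\bf Proposition 2.} {\it On the cut, $\theta M/M\geq-a$ and
$\theta\varphi>0$. As $x\to+\infty$,
$$\varphi\to\alpha,\qquad t\to-\rho_\infty e^{-i\alpha}=-c+i\pi,\qquad R\to-c .$$}
{\bf Proof.} The substitution $y=xv$ in \eqref{cauchy} gives
$$\re J_k(x)=\frac1{k!}\int_0^\infty V(xv)\frac{(-\log v)^k}{v-1}\,\dd v ,$$
with a principal value for $k=0$. By Proposition 1, $x^aV(x)$ is
nondecreasing. Hence so is $x^aM(x)$, which is the first assertion.

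Let $U=\re J_0$. Since $V(1)=0$, we may differentiate under the integral sign,
and the Wronskian of $U$ and $V$ is
$$U\theta V-V\theta U
=V(x)\int_{1/x}^\infty V(xv)\,\frac{\ell(x)-\ell(xv)}{v-1}\,\dd v>0 .$$
Thus $\theta\varphi=\pi(U\theta V-V\theta U)/|J_0|^2>0$. (Monotonicity
arguments of this kind for Cauchy transforms are familiar, cf. [12], [14].)

Finally, $V(xv)/V(x)\to v^{-a}$ as $x\to\infty$. For large $x$ this ratio is at
most $v^{-a}$ if $v\leq1$, at most $v^{-a/2}$ if $v\geq1$, and uniformly
Lipschitz near $v=1$. The principal value of
$\int_0^\infty v^{-a}(v-1)^{-1}\dd v$ is $\pi\cot\pi a$. This formula and its
derivatives in $a$ give, by dominated convergence,
$$\frac{J_0}V\to\frac{\pi e^{i\alpha}}{\sin\alpha},\qquad
\frac{J_1}V\to-\frac{\pi^2}{\sin^2\alpha},\qquad
\frac{J_2}V\to\frac{\pi^3\cos\alpha}{\sin^3\alpha}.$$
The stated limits follow. $\Box$

\vspace{2ex}\noindent
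{\bf Proposition 3.} {\it On the cut, $P$ satisfies the equation with real
coefficients
\begin{equation}\label{second}
\theta R\;\theta^2P-\theta^2R\;\theta P+\frac{P}{(x-1)M^2}=0 .
\end{equation}
Moreover,}
\begin{equation}\label{area}
\theta R=K\rho^{-2}\,\theta\varphi,\qquad K=16\pi^3/\kappa .
\end{equation}

\noindent
{\bf Proof.} Let $W$ denote the Wronskian with respect to $\theta$. We first
recall why
\begin{equation}\label{yuk}
(1-x)\,W(J_0,J_1,J_2)=J_0 ,
\end{equation}
which is a form of the standard formula for the Yukawa coupling [2]. The
operator in \eqref{eq} is formally self-adjoint with respect to $\dd x/x$. Its
leading coefficient is $1-x$, and the Wronskian of a basis of solutions is
a constant multiple of $(1-x)^{-2}$. The Wronskian of three solutions, divided
by the leading coefficient and by the full Wronskian, solves the adjoint
equation. So the left side of \eqref{yuk} solves \eqref{eq}. It is
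single-valued near $x=0$ and tends to $1$ there, so it equals $J_0$.

Now $W(J_0,J_1,J_2)=J_1^3\,W(1,P,R)$ and $J_0=-J_1P$. Hence \eqref{yuk} is
the same as \eqref{second}.

Let $S=\im(\overline P\,\theta P)=\rho^{-2}\theta\varphi>0$. Multiplying
\eqref{second} by $\overline P$ and taking the imaginary part, we get
$\theta R\;\theta S=\theta^2R\;S$. So $\theta R=KS$ for a constant $K$. To find
it, let $x\to1^+$. By \eqref{one},
$$\theta P=O(|\log(x-1)|),\qquad\theta^2P\sim-\frac{\beta P(1)}{x-1},\qquad
S\to\pi\beta P(1)^2 .$$
Then \eqref{second} gives $\theta R(1)=1/(\beta M(1)^2)$. Consequently
$K=1/(\pi\beta^2J_0(1)^2)=1/(\pi V'(1)^2)=16\pi^3/\kappa$. $\Box$

\vspace{2ex}
Consider now the function $u=J_0\,\theta t$, which is holomorphic in
${\cal D}$. On the cut,
\begin{equation}\label{u}
u=M\,\frac{\theta P}P=M\,(-\theta\log\rho+i\,\theta\varphi).
\end{equation}
By Proposition 2 its imaginary part is positive there. We write
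$\gamma=\arg u\in(0,\pi)$ on the cut.

\vspace{2ex}\noindent
{\bf Proposition 4.} {\it The function $u$ is positive on $(-\infty,1)$ and has
positive imaginary part in the upper half-plane. On the cut,
\begin{equation}\label{turn}
\theta(\gamma+\varphi)=\frac{\rho^2}{K(x-1)|u|^2}.
\end{equation}
Moreover, $\gamma\to0$ as $x\to1^+$, and $\gamma$ has a limit not exceeding
$\pi/2$ as $x\to+\infty$.}

\vspace{2ex}\noindent
{\bf Proof.} We have $u=\theta J_1-J_1\,\theta J_0/J_0$. By \eqref{one} and
\eqref{infty},
$$u\sim-\beta M(1)\log(1-x)\quad(x\to1),\qquad u=O(|x|^{-a/2})\quad(x\to\infty).$$
The first relation gives $\gamma\to0$. Apply Cauchy's formula to the contour
formed by a large circle, the two sides of the cut and a small circle around
$1$. The contributions of the circles tend to zero, and $u$ takes conjugate
values on the two sides. Hence
$$u(x)=\frac1\pi\int_1^\infty\frac{\im u(y)}{y-x}\,\dd y,\qquad x\in{\cal D}.$$
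As $\im u(y)>0$, the first assertion follows.

By \eqref{u}, $\gamma+\varphi$ is the argument of $\theta P$. Divide
\eqref{second} by $\theta R\,\theta P$ and take the imaginary part. Using
\eqref{u} we get
$$\theta(\gamma+\varphi)=-\frac{\im(M/u)}{(x-1)M^2\,\theta R}
=\frac{\theta\varphi}{(x-1)|u|^2\,\theta R}.$$
By \eqref{area} this is \eqref{turn}.

By \eqref{infty}, $u\sim C(-x)^{-\nu}\log^j(-x)$ at infinity, and $C>0$ because
$u>0$ on the negative axis. Thus $\gamma\to\pi\nu$. Since $\gamma+\varphi$ is
bounded, the right side of \eqref{turn} is integrable at infinity with respect
to $\dd x/x$. As $\rho\to\rho_\infty>0$, this forces $\nu\leq\frac12$. $\Box$

\vspace{2ex}\noindent
{\bf Proof of Theorem 1.} We have seen that $J_0$ has no zeros in ${\cal D}$.
By Proposition 4 the same is true of $u$, and hence of $\theta t=u/J_0$. The
assertions on $\varphi$ and the limits at infinity are in Proposition 2, and
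the limits at $x=1$ follow from \eqref{one}. In view of \eqref{u}, it remains
to prove that $\gamma<\pi/2$ on the cut.

Cons(x)=-\arg(1-x)-2\arg u(x)$. Let $\omega=1/((1-x)u^2)$. By Proposition 4,
$$h=\arg\omega=-\arg(1-x)-2\arg u$$
is a bounded harmonic function in the upper half-plane. It equals $0$ on
$(-\infty,1)$ and $\pi-2\gamma$ on the cut. Along the cut it tends to $\pi$
at $x=1$ and has a nonnegative limit at infinity.

Suppose that $\gamma\geq\pi/2$ somewhere. Then the restriction of $h$ to the
cut attains its minimum at some point $x_*>1$, and $h(x_*)\leq0$. At this point
$$\gamma\geq\pi/2,\qquad\theta\gamma=0,\qquad\theta^2\gamma\leq0 .$$
By the minimum principle for bounded harmonic functions, $h\geq h(x_*)$ in the
whole upper half-plane. So the derivative of $h$ at $x_*$ in the upward
direction is nonnegative. By the Cauchy--Riemann equations, this means that
$\theta\log|\omega|\geq0$ at $x_*$. Also $\theta\log\rho\geq0$ at $x_*$, by
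\eqref{u}.

On the cut $|u|^{-2}=(x-1)|\omega|$ and $\theta\varphi=|u|\sin\gamma/M$. Hence
\eqref{turn} can be written as
$$\theta\gamma=\frac{\rho^2|\omega|}K-\frac{\sin\gamma}{M\sqrt{(x-1)|\omega|}} .$$
At $x_*$ both terms on the right are equal to $\theta\varphi>0$. Applying
$\theta$ and using $\theta\gamma=0$, we obtain at $x_*$
$$\frac{\theta^2\gamma}{\theta\varphi}
=2\,\theta\log\rho+\frac32\,\theta\log|\omega|+\frac{x}{2(x-1)}
+\frac{\theta M}M>\frac12-a\geq0 .$$
This contradicts $\theta^2\gamma\leq0$ and completes the proof. $\Box$

\head{3. The applications}
In this section we prove Theorems 2 and 3. By Theorem 1 we may regard $\rho$ as
a decreasing function of $\varphi\in[0,\alpha]$. Put $Z=\rho e^{i\varphi}$, so
that $t=-\overline Z$ on the cut, and define
\begin{equation}\label{E}
E(s)=16\pi^2\int_0^\alpha\im\big[(sZ-1)e^{sZ}\big]\,\frac{\dd\varphi}{\rho^2},
\qquad s>0 .
\end{equation}

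\noindent
{\bf Lemma 1.} {\it For every $d\geq1$ one has
$d^3N_d=E(d)+(-1)^d\kappa\,e^{cd}$.}

\vspace{2ex}\noindent
{\bf Proof.} By \eqref{def}, $d^2N_d/\kappa$ is the residue at $x=0$ of the
form $q^{-d}\dd\Phi$, which has no other pole in ${\cal D}$. We integrate
this form over the contour used in Proposition 4. Near $x=1$, the function
$q^{-d}$ is bounded and $\theta\Phi$ grows at most logarithmically. At infinity
$t$ and $\Phi=tR-t^2/2$ have finite limits, so $q^{-d}$ is bounded and
$\theta\Phi\to0$ by \eqref{infty}. Hence the circles do not contribute, and
$$\frac{d^2N_d}\kappa=\frac1\pi\im\int_{x=1}^{\infty}e^{-dt}\,\dd\Phi,
\qquad \dd\Phi=(R-t)\,\dd t+t\,\dd R .$$
Integration by parts gives
$$\int e^{-dt}\,\dd\Phi=\Big[\frac{t-R}d\,e^{-dt}+\frac{e^{-dt}}{d^2}\Big]_{x=1}^\infty
+\frac1d\int(1+dt)\,e^{-dt}\,\dd R .$$
At $x=1$ the bracket is real. At infinity, $t-R\to i\pi$ and
$e^{-dt}\to(-1)^de^{cd}$ by Proposition 2. Since $R$ is real, we get
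$$\frac{d^3N_d}\kappa=(-1)^de^{cd}
+\frac1\pi\int\im\big[(1+dt)e^{-dt}\big]\,\dd R .$$
It remains to substitute $t=-\overline Z$ and, by \eqref{area},
$\dd R=16\pi^3\kappa^{-1}\rho^{-2}\dd\varphi$. $\Box$

\vspace{2ex}
The integrand in \eqref{E} oscillates when $s$ is large. The monotonicity of
$\rho$ allows us to deal with this term by term.

\vspace{2ex}\noindent
{\bf Lemma 2.} {\it One has $E(s)=\sum_{j\geq2}e_js^j$, where all $e_j\geq0$
and $e_2>0$. If $d$ is odd, then
$$E(d)\geq\kappa\,e^{cd}\,(1+\delta^2/4),\qquad\delta=\pi d\tan(\alpha/2).$$}
{\bf Proof.} Since $(w-1)e^w=-1+\sum_{j\geq2}(j-1)w^j/j!$, we have
$$e_j=16\pi^2\,\frac{j-1}{j!}\int_0^\alpha\rho^{j-2}\sin j\varphi\,\dd\varphi .$$
In particular $e_2=8\pi^2\sin^2\alpha>0$. Integrating by parts and using that
$\rho^{j-2}$ is nonincreasing, we obtain
$$j\int_0^\alpha\rho^{j-2}\sin j\varphi\,\dd\varphi
=\rho_\infty^{j-2}(1-\cos j\alpha)-\int_0^\alpha(1-\cos j\varphi)\,\dd(\rho^{j-2})
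\geq\rho_\infty^{j-2}(1-\cos j\alpha).$$
So $e_j\geq0$. Put $r=d\rho_\infty$. As $(j-1)/j\geq\frac12$,
$$E(d)\geq8\sin^2\alpha\sum_{j\geq2}\frac{r^j(1-\cos j\alpha)}{j!}
=8\sin^2\alpha\,\big[e^r-\re e^{re^{i\alpha}}-r(1-\cos\alpha)\big].$$
Here $re^{i\alpha}=cd+i\pi d$ and $r(1-\cos\alpha)=\delta$, so $r=cd+\delta$.
For odd $d$, since $c\geq0$, the last bracket is
$$e^{cd+\delta}+e^{cd}-\delta\geq e^{cd}(e^\delta+1-\delta)
\geq e^{cd}(2+\delta^2/2).$$
Finally, $16\sin^2\alpha\geq\kappa$. $\Box$

\vspace{2ex}\noindent
{\bf Proof of Theorem 2.} By Lemmas 1 and 2, $d^3N_d>\kappa e^{cd}$ for even
$d$, and $d^3N_d\geq\kappa e^{cd}\delta^2/4$ for odd $d$. So $N_d>0$, and in
particular $n_1=N_1>0$.

Let $\mu$ be the M\"obius function. Inverting \eqref{def} and using Lemma 1,
we get
\begin{equation}\label{mob}
d^3n_d=\sum_{k\mid d}\mu(k)E(d/k)
+\kappa\sum_{k\mid d}\mu(k)(-1)^{d/k}e^{cd/k}.
\end{equation}
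For $j\geq0$,
$$\sum_{k\mid d}\mu(k)(d/k)^j=d^j\prod_{p\mid d}(1-p^{-j})\in[0,d^j],$$
where $p$ runs over primes. We apply this identity to Taylor series with
nonnegative coefficients. By Lemma 2, the first sum in \eqref{mob} is at least
$E(d)\prod_{p\mid d}(1-p^{-2})>0$. Likewise
$$B(d):=\sum_{k\mid d}\mu(k)e^{cd/k}\in[0,e^{cd}].$$

If $4\mid d$, the second sum in \eqref{mob} equals $B(d)\geq0$. If $d=2m$
with $m$ odd, it equals $\sum_{k\mid m}\mu(k)(e^{2cm/k}+e^{cm/k})$, which is
nonnegative for the same reason. So $n_d>0$ for even $d$.

If $d\geq3$ is odd, the second sum equals $-B(d)$, and
$\prod_{p\mid d}(1-p^{-2})>8/\pi^2$. When $a\geq\frac1{12}$ we have
$\delta>3\pi^2a/2>1$. Lemma 2 then yields
$$d^3n_d\geq\kappa\,e^{cd}\Big(\frac8{\pi^2}\cdot\frac54-1\Big)>0,$$
because $\pi^2<10$. All cases in Table 1 have $a\geq\frac1{10}$. $\Box$

\vspace{2ex}
For large $d$, the integral \eqref{E} is governed by a neighbourhood of
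$\varphi=0$.

\vspace{2ex}\noindent
{\bf Lemma 3.} {\it Let $g$ be a bounded measurable function on $(0,\alpha)$
with limit $g_0$ at $\varphi=0$. Then, as $d\to\infty$,
\begin{align*}
\int_0^\alpha g\,e^{d\rho\cos\varphi}\sin(d\rho\sin\varphi)\,\dd\varphi
&=(g_0+o(1))\,\frac{\pi^2e^{\rho_0d}}{\rho_0\,d\log^2d},\\
\int_0^\alpha\varphi^j\,e^{d\rho\cos\varphi}\,\dd\varphi
&=O\Big(\frac{e^{\rho_0d}}{(d\log d)^{j+1}}\Big),\qquad j=0,1.
\end{align*}}
{\bf Proof.} By \eqref{one}, as $x\to1^+$,
\begin{equation}\label{cusp}
\frac{\dd\varphi}{\dd x}\to\pi\beta,\qquad
\rho=\rho_0\Big(1-\frac\varphi\pi\log\frac1\varphi+O(\varphi)\Big).
\end{equation}
Since $\rho$ decreases, for large $d$ we have $\rho\leq\rho_0-d^{-1/2}$ when
$\varphi\geq d^{-1/2}$. This range contributes $O(e^{\rho_0d-\sqrt d})$.

In the remaining range put $\varphi=\pi v/(\rho_0d\log d)$. By \eqref{cusp},
$d(\rho_0-\rho\cos\varphi)$ is at least $v/3$ for large $d$, and it tends to
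$v$ for each fixed $v>0$. Moreover $\log d\cdot\sin(d\rho\sin\varphi)$ is at most
$\pi v$ in absolute value and tends to $\pi v$. Both assertions follow by
dominated convergence, as $\int_0^\infty ve^{-v}\dd v=1$. $\Box$

\vspace{2ex}\noindent
{\bf Proof of Theorem 3.} We have
$$\im\big[(dZ-1)e^{dZ}\big]
=e^{d\rho\cos\varphi}\big[d\rho\cos\varphi\,\sin(d\rho\sin\varphi)+O(d\varphi)\big],$$
where $O(d\varphi)$ is at most a constant times the product of $d$ and
$\varphi$. Lemma 3 with $g=\rho^{-1}\cos\varphi$ gives
$$E(d)\sim\frac{16\pi^4}{\rho_0^2}\,\frac{e^{\rho_0d}}{\log^2d}.$$
Since $c<\rho_\infty<\rho_0$, Lemma 1 gives the formula for $N_d$. By M\"obius
inversion, $d^3(n_d-N_d)=O(d\,e^{\rho_0d/2})$, so $n_d\sim N_d$. $\Box$

\vspace{2ex}\noindent
{\bf Two further consequences.}
Theorem 1 applies to other expansions in $q$. Fix $X>1$ so large that
$|q|^{-1}\leq e^{\rho_0-\eta}$ on the circle $|x|=X$, for some $\eta>0$. This is
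possible because $|q|^{-1}\to e^c$ at infinity. Below we integrate over this
circle, the two sides of the segment $[1,X]$, and a shrinking circle around
$1$. The first circle contributes $O(e^{(\rho_0-\eta)d})$.

We begin with the mirror map $x=\sum_{d\geq1}b_dq^d$, the inverse of $q(x)$.
Its radius of convergence and its signs are the subject of the conjectures
in [10].

\vspace{2ex}\noindent
{\bf Theorem 4.} {\it Assume {\rm (H)}. Then
$$b_d\sim-\frac{e^{\rho_0d}}{\beta\rho_0\,d^2\log^2d},\qquad
\beta=\frac{\sqrt\kappa}{4\pi^2J_0(1)} .$$
In particular, the mirror map has radius of convergence $q(1)=e^{-\rho_0}$, and
all but finitely many of its coefficients are negative.}

\vspace{2ex}\noindent
{\bf Proof.} By Lagrange's formula, $db_d$ is the residue of $q^{-d}\dd x$ at
$x=0$. Hence
$$db_d=-\frac1\pi\int_1^Xe^{d\rho\cos\varphi}\sin(d\rho\sin\varphi)\,\dd x
+O(e^{(\rho_0-\eta)d}).$$
Apply Lemma 3, with $g=\dd x/\dd\varphi$ for $x<X$ and $g=0$ otherwise.
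By \eqref{cusp}, $g_0=1/(\pi\beta)$. $\Box$

\vspace{2ex}
We end with the genus one Gromov--Witten invariants $N_{1,d}$ of the quintic.
Zinger [16] proved that
$$\sum_{d\geq1}N_{1,d}\,q^d=G:=\frac{25}{12}\Big(t-\log\frac x{5^5}\Big)
-\frac{31}3\log J_0-\frac1{12}\log(1-x)-\frac12\log\theta t .$$
The next statement is the genus one case of the law predicted in [1].

\vspace{2ex}\noindent
{\bf Theorem 5.} {\it For the quintic, $N_{1,d}\sim e^{\rho_0d}/(12d)$.}

\vspace{2ex}\noindent
{\bf Proof.} By Theorem 1, $G$ is holomorphic in ${\cal D}$, and $dN_{1,d}$ is
the residue of $q^{-d}G'\dd x$ at $x=0$. By \eqref{one},
$(1-x)G'\to\frac1{12}$ as $x\to1$. So the shrinking circle contributes
$e^{\rho_0d}/12$, while the segment contributes
$$\frac1\pi\int_1^X\big(\re G'\,\im q^{-d}+\im G'\,\re q^{-d}\big)\,\dd x .$$
On the segment, $\re G'=O(1/\varphi)$ and
$|\im q^{-d}|\leq d\rho\varphi\,e^{d\rho\cos\varphi}$. By Lemma 3 the first
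term gives $O(e^{\rho_0d}/\log d)$. Next, $\arg\theta t=\gamma-\varphi$, and
$\gamma+\varphi$ is monotone and bounded by \eqref{turn}. It follows that
$\im G'$ is integrable on $(1,X)$. Since $|q^{-d}|\leq e^{\rho d}$ and
$\rho<\rho_0$, the second term gives $o(e^{\rho_0d})$ by dominated
convergence. $\Box$

\vspace{4ex}
\noindent
{\bf References}

\small
\begin{enumerate}
\renewcommand{\labelenumi}{[\arabic{enumi}]}
\item M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, Kodaira--Spencer theory of
gravity and exact results for quantum string amplitudes, {\em Comm. Math.
Phys.} {\bf 165} (1994), 311--427.
\item P. Candelas, X. de la Ossa, P. Green, L. Parkes, A pair of Calabi--Yau
manifolds as an exactly soluble superconformal theory, {\em Nuclear Phys. B}
{\bf 359} (1991), 21--74.
\item T. Coates, A. Corti, Y.-P. Lee, H.-H. Tseng, The quantum orbifold
cohomology of weighted projective spaces, {\em Acta Math.} {\bf 202} (2009),
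139--193.
\item A. Eskin, M. Kontsevich, M. M\"oller, A. Zorich, Lower bounds for
Lyapunov exponents of flat bundles on curves, {\em Geom. Topol.} {\bf 22}
(2018), 2299--2338.
\item S. Filip, Uniformization of some weight 3 variations of Hodge structure,
the Anosov property, and Lyapunov exponents, arXiv:2110.07533.
\item L. Gavrilov, I. D. Iliev, Two-dimensional Fuchsian systems and the
Chebyshev property, {\em J. Differential Equations} {\bf 191} (2003), 105--120.
\item A. Givental, Equivariant Gromov--Witten invariants, {\em Internat. Math.
Res. Notices} (1996), no. 13, 613--663.
\item I. S. Gradshteyn, I. M. Ryzhik, {\em Table of Integrals, Series, and
Products}, 7th ed., Academic Press (2007).
\item I. A. Ibragimov, On the composition of unimodal distributions,
{\em Theory Probab. Appl.} {\bf 1} (1956), 255--260.
\item C. Krattenthaler, T. Rivoal, Analytic properties of mirror maps,
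{\em J. Aust. Math. Soc.} {\bf 92} (2012), 195--235.
\item B. Lian, K. Liu, S.-T. Yau, Mirror principle I, {\em Asian J. Math.}
{\bf 1} (1997), 729--763.
\item J.-G. Liu, R. L. Pego, On generating functions of Hausdorff moment
sequences, {\em Trans. Amer. Math. Soc.} {\bf 368} (2016), 8499--8518.
\item G. S. Petrov, The Chebyshev property of elliptic integrals,
{\em Funct. Anal. Appl.} {\bf 22} (1988), no. 1.
\item S. Ruscheweyh, L. Salinas, T. Sugawa, Completely monotone sequences and
universally prestarlike functions, {\em Israel J. Math.} {\bf 171} (2009),
285--304.
\item J. Wang, A mirror theorem for Gromov--Witten theory without convexity,
arXiv:1910.14440.
\item A. Zinger, The reduced genus 1 Gromov--Witten invariants of Calabi--Yau
hypersurfaces, {\em J. Amer. Math. Soc.} {\bf 22} (2009), 691--737.
\item A. Zinger, The genus 0 Gromov--Witten invariants of projective complete
intersections, {\em Geom. Topol.} {\bf 18} (2014), 1035--1114.
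\end{enumerate}
\end{document}
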